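\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\ovl}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\rk}{\operatorname{rk}}

\title{Squared Dehn twists and deformation classes\\ invisible to Gromov--Witten theory}
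\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even dimension at least six, we construct a closed manifold with infinitely many pairwise deformation inequivalent symplectic forms which have the same cohomology class, homotopic almost complex structures, and the same Gromov--Witten invariants. In dimension at least eight, each form tames an almost complex structure with no closed holomorphic curves. The examples are built from four-dimensional squared Dehn twists whose fragility is obstructed by a symmetry.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Lagrangian sphere $S$ in a symplectic four-manifold $(M,\omega)$ determines a Dehn twist $\tau_S$. Seidel showed that $\tau_S^2$ is smoothly isotopic to the identity, although Floer theory often rules out a symplectic isotopy \cite{seidelknot,seidellectures}. He also found that this rigidity is \emph{fragile}: it disappears under arbitrarily small changes of $\omega$ which give $S$ nonzero area. Siegel \cite{siegel} proved a Floer-theoretic counterpart, where $\omega$ is kept fixed and the Fukaya category is twisted by a closed two-form with nonzero period on $S$. That result underlies the subflexible Weinstein manifolds of Murphy--Siegel \cite{murphysiegel}.

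Because of fragility, manifolds built from $\tau_S^2$ tend to become standard once the cohomology class of the symplectic form is allowed to move. They would therefore seem irrelevant to the classification of closed symplectic manifolds up to deformation. In that problem, the inequivalent pairs known to me are told apart either by classical data such as the first Chern class \cite{mcmullentaubes,smith}, or by counts of closed holomorphic curves \cite{ruan,ionelparker}; see \cite{salamon} for a survey. One is led to ask whether these are the only obstructions. Do the classical data and the Gromov--Witten invariants determine a symplectic form up to deformation? Is this at least true when there are no holomorphic curves to count?

Our main result answers both questions in the negative.

\begin{thm}\label{thm:main}
For every $N \geq 3$ there is a smooth complex projective variety $X$ of complex dimension $N$ with symplectic forms $\omega^{(0)},\omega^{(1)},\omega^{(2)},\dots$, the first of which is K\"ahler, such that:
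\begin{enumerate}
\item the forms are cohomologous, and homotopic through nondegenerate two-forms;
\item their Gromov--Witten invariants agree, in every genus and every class $\beta \in H_2(X;\Z)$;
\item if $N \geq 4$, each of them tames an almost complex structure with no closed holomorphic curves;
\item no two of them are deformation equivalent, even after applying a diffeomorphism of $X$;
\item their pullbacks to a certain double cover of $X$ are all deformation equivalent.
\end{enumerate}
\end{thm}

\noindent To my knowledge, these are the first deformation inequivalent closed symplectic manifolds satisfying (1) and (2). By (3), for $N \geq 4$ they also cannot be separated by refinements of Gromov--Witten theory with values in $K$-theory or bordism, since the moduli spaces of nonconstant curves are empty. The examples are not simply connected, and the theorem says nothing about real dimension four.

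\medskip

The construction starts with a double cover $M$ of an abelian surface, branched along an ample curve, and a Lagrangian sphere $S \subset M$ on which the covering involution $\iota$ acts as a reflection. Let $Y_k$ be the symplectic $M$-bundle over $T^{2N-4}$ whose monodromy is the $k$th power of a squared Dehn twist about $S$ along the first circle, and is trivial along the others. Call a symplectic form \emph{toral} if its cohomology class is a sum of products of degree one classes. The forms on the $Y_k$ are toral. The next theorem shows that fragility has to leave this class of forms.

\begin{thm}\label{thm:toral}
For $k,l \geq 0$, the manifolds $Y_k$ and $Y_l$ are deformation equivalent. They are deformation equivalent through toral forms only if $k=l$.
\end{thm}

\noindent To obtain Theorem \ref{thm:main}, we divide $Y_k$ by a free involution which acts by $\iota$ on the fibers. The class of $S$ dies in the real homology of the quotient, and in fact \emph{every} symplectic form on the quotient is toral. Thus neither the deformations used by Seidel nor the B-fields used by Siegel are available. On the other hand, the quotients remain smoothly standard for even $k$.

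The invariant behind Theorem \ref{thm:toral} is the Floer homology of a non-Hamiltonian flow, taken in a noncontractible class of loops. Floer theory for such flows goes back to L\^e--Ono \cite{leono} and Burghelea--Haller \cite{burgheleahaller}. The idea that flux on a symplectic mapping torus remembers the monodromy is Seidel's \cite{seidelflux}. He used it to find manifolds which are deformation equivalent but not symplectomorphic; see also \cite{kartal}. The point here is that, if the flux is tied to the symplectic class in the right way, the resulting group survives arbitrarily large toral deformations. The energy estimate which proves this follows the use of quadratic isoperimetric inequalities by Bae--Frauenfelder \cite{baefrauenfelder} and Frauenfelder--Merry--Paternain \cite{fmp}. Gromov--Witten invariants of mapping tori were studied by Ionel--Parker \cite{ionelparker}.

\medskip

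Here is an outline. In \S\ref{sec:floer} we define the invariant and prove its deformation invariance. In \S\ref{sec:tori} we construct the examples and determine their topology. In \S\ref{sec:curves} we analyze their closed holomorphic curves. In \S\ref{sec:growth} we compute the growth of their Floer homology and complete the proofs.

\section*{Conventions}
\begin{itemize}
\item Closed symplectic manifolds $(X,\omega)$ and $(X',\omega')$ are \emph{deformation equivalent} if there is a diffeomorphism $f:X \to X'$ and a path of symplectic forms from $\omega$ to $f^*\omega'$.
\item Hamiltonian vector fields are defined by $\omega(\cdot,X_H) = dH$, and $\phi_H^t$ is the flow of $X_H$.
\item Floer homology is ungraded, with coefficients in $\F_2$. We write $\rk$ for its dimension.
\item A \emph{closed holomorphic curve} is a nonconstant holomorphic map from a closed connected Riemann surface.
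\item All of our manifolds are symplectically aspherical, and Gromov--Witten invariants are understood in the sense of Ruan--Tian \cite{ruantian}.
\end{itemize}

\section{Floer homology along a deformation}\label{sec:floer}

\subsection{Toral forms and the action functional}

Let $X$ be a closed connected manifold and put $\Gamma := H_1(X;\Z)/\text{torsion}$. Fix a smooth map
\[
a: X \to (\Gamma \otimes \R)/\Gamma
\]
inducing the identity on $\Gamma$. It is unique up to homotopy. We assume in this section that $a^*$ is injective on $H^2(\,\cdot\,;\R)$.

\begin{definition}
A class in $H^2(X;\R)$ is \emph{toral} if it lies in the image of $a^*$, or equivalently if it is a sum of products of degree one classes. A closed two-form is toral if its class is.
\end{definition}

A toral form $\eta$ can be written as $\eta = a^*\ovl{\eta} + d\zeta$, where $\ovl{\eta}$ is a uniquely determined constant two-form on the torus. Using Hodge theory, we choose $\zeta$ to depend linearly on $\eta$. Note that $\eta$ has zero integral over every sphere.

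Fix $\gamma \in \Gamma$, and let $\calL_\gamma$ be the space of loops $x:\R/\Z \to X$ representing $\gamma$. For $x \in \calL_\gamma$, a lift of $a \circ x$ to $\Gamma \otimes \R$ has the form $t\gamma + y(t)$ with $y$ periodic. Set
\[
\theta_\eta := a^*\big(\ovl{\eta}(\cdot,\gamma)\big), \qquad
\calA_\eta(x) := \frac{1}{2}\int_0^1 \ovl{\eta}(y,\dot y)\,dt + \int x^*\zeta.
\]
Here $\theta_\eta$ is a closed one-form on $X$. The number $\calA_\eta(x)$ does not depend on the lift, because adding a constant to $y$ does not change the first integral. Differentiating gives
\begin{equation}\label{eq:dA}
d\calA_\eta(x)\,\xi = \int_0^1 \big(\eta(\xi,\dot x) - \theta_\eta(\xi)\big)\,dt.
\end{equation}
Replacing $y$ by $y - y(0)$, we also get
\begin{equation}\label{eq:iso}
|\calA_\eta(x)| \leq C\big(1 + \|\dot x\|_{L^2}^2\big),
\end{equation}
where $C$ can be chosen uniformly for $\eta$ in a compact family.

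Now let $\omega$ be a toral symplectic form. Given a Hamiltonian $H:\R/\Z \times X \to \R$, define a symplectic vector field $V_t$ and an action functional by
\[
\omega(\cdot,V_t) = \theta_\omega + dH_t, \qquad \calA(x) := \calA_\omega(x) - \int_0^1 H_t(x(t))\,dt.
\]
By \eqref{eq:dA}, the critical points of $\calA$ are the one-periodic orbits of $V_t$ in $\calL_\gamma$. For generic $H$ they are nondegenerate, hence finite in number. Choose a generic loop $J_t$ of $\omega$-tame almost complex structures, and consider the equation
\begin{equation}\label{eq:floer}
\bdy_s u + J_t(\bdy_t u - V_t) = 0, \qquad u: \R \times \R/\Z \to X.
\end{equation}
A solution with limits $x_\pm$ at $s = \pm\infty$ has energy $\calA(x_+) - \calA(x_-)$, and there are no holomorphic spheres. The usual construction therefore gives a finite-dimensional chain complex over $\F_2$, whose differential decreases $\calA$. We denote its homology by $HF(X,\omega;\gamma)$. Changing $a$ changes $\theta_\omega$ by an exact form, which can be absorbed into $H$.

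\subsection{Deformation invariance}

\begin{prop}\label{prop:invariance}
The group $HF(X,\omega;\gamma)$ is independent of $H$ and $J$. If $\omega_0$ and $\omega_1$ are joined by a path of toral symplectic forms, then $HF(X,\omega_0;\gamma) \cong HF(X,\omega_1;\gamma)$ for every $\gamma \in \Gamma$.
\end{prop}

\begin{proof}
Choose a smooth path of data $(\omega_\lambda,H_\lambda,J_\lambda)$, $\lambda \in [0,1]$, joining regular data at the two ends. Let $V_\lambda$ and $\calA_\lambda$ be the associated vector fields and action functionals. Note that the flux $[\theta_{\omega_\lambda}]$ varies with $\lambda$.

For a function $\lambda:\R \to [0,1]$ which is locally constant outside a compact set, consider finite energy solutions of \eqref{eq:floer} with the data at parameter $\lambda(s)$. Write $u_s := u(s,\cdot)$ and
\[
e(s) := \int_0^1 \omega_{\lambda(s)}(\bdy_s u, J\bdy_s u)\,dt, \qquad E(u) := \int_\R e(s)\,ds.
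\]
The equation gives $\bdy_t u = V + J\bdy_s u$, so $\|\bdy_t u_s\|_{L^2}^2 \leq C_1(1+e(s))$. Applying \eqref{eq:iso} to the toral forms $\bdy_\lambda\omega_\lambda$, we obtain
\[
\big|(\bdy_\lambda \calA_\lambda)(u_s)\big| \leq C_2(1+e(s)).
\]
The constants depend on the path of data, but not on the function $\lambda(s)$. By \eqref{eq:dA},
\[
\frac{d}{ds}\calA_{\lambda(s)}(u_s) = e(s) + \lambda'(s)\,(\bdy_\lambda\calA_\lambda)(u_s).
\]
Call $\lambda(s)$ \emph{slow} if $|\lambda'| \leq 1/(2C_2)$ and $\int|\lambda'| \leq 2$. For a slow function, integration gives
\[
E(u) \leq \calA_{\lambda(+\infty)}(x_+) - \calA_{\lambda(-\infty)}(x_-) + 2C_2 + \tfrac{1}{2}E(u).
\]
This is a uniform energy bound. It persists, with slightly different constants, under the small perturbations needed for transversality. Since each $\omega_\lambda$ vanishes on spheres, there is no bubbling.

Slow monotone functions from $0$ to $1$ and from $1$ to $0$ therefore define continuation maps in both directions. By gluing, each composition is the continuation map of a slow function which goes to the other endpoint and returns. The linear homotopy from this function to the constant one consists of slow functions. Hence both compositions are chain homotopic to the identity. Taking $\omega_\lambda$ constant proves the first assertion.
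\end{proof}

\section{Mapping tori and their quotients}\label{sec:tori}

\subsection{The fiber}\label{subsec:fiber}

Let $A$ be an abelian surface, $L$ a very ample line bundle on it, and $\omega_A$ the flat K\"ahler form representing $c_1(L)$. Take a Lefschetz pencil $f_t$ of sections of $L^{\otimes 2}$ such that $\{f_0 = 0\}$ is nodal. For a small $t \neq 0$, put
\[
M := \{z \in L \;:\; z^2 = f_t\}.
\]
This is a smooth projective surface, with a branched double covering $\pi: M \to A$ and an involution $\iota(z) = -z$. For small $\delta>0$, the form $\omega_A + \delta\, dd^c|z|^2$ is K\"ahler on a disk bundle containing all the nearby double covers. Let $\omega_M$ be its restriction to $M$. We will use the following standard facts.
\begin{itemize}
\item We have $\iota^*\omega_M = \omega_M$ and $[\omega_M] = \pi^*[\omega_A] = -c_1(M)$.
\item The $\iota$-invariant part of $H^*(M;\R)$ is $\pi^*H^*(A;\R)$.
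\item The map $\pi$ induces an isomorphism on $H_1$ modulo torsion. It is surjective because $\pi$ is ramified, and the ranks agree because $H^1(A;L^{-1}) = 0$.
\end{itemize}

Let $S \subset M$ be the Lagrangian vanishing cycle of the node at $t=0$. It is $\iota$-invariant, since symplectic parallel transport commutes with $\iota$. At the node, $\iota$ has eigenvalues $(-1,1,1)$, so it acts on the thimble, and hence on $S$, as a reflection. By the equivariant Weinstein neighborhood theorem, we can identify a neighborhood of $S$ with
\[
U := \{r < \rho\} \subset T^*S^2, \qquad r := |p|,
\]
so that $\iota$ is induced by a reflection of the unit round sphere. We take $\rho$ small enough that the identification extends to a slightly larger disk bundle. The function $r$ generates the geodesic flow, which is a free circle action of period $2\pi$ on $U \setminus S$ commuting with $\iota$.

Since $\pi(\ovl{U})$ has a contractible neighborhood, there is a smooth self-map of $A$ which is homotopic to the identity and constant on $\pi(U)$. Let $a_M: M \to A$ be its composition with $\pi$. Thus $a_M$ is homotopic to $\pi$, is $\iota$-invariant, and is constant on $U$.

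A \emph{profile} is a smooth function $h:[0,\rho] \to \R$ which is constant near $0$, and whose derivative near $\rho$ is a constant in $2\pi\Z$, called the \emph{final slope}. We view $h(r)$ as a Hamiltonian on $U$. Its time-one map is the identity near $S$ and near $\bdy U$. It extends by the identity to a symplectomorphism $\psi_h$ of $M$ commuting with $\iota$.

Fix a profile $G$ with final slope $2\pi$ and put $\psi := \psi_G$. Up to inversion, this is the standard model for $\tau_S^2$. We need two results of Seidel.

\begin{thm}[{\cite{seidelknot}, \cite[\S 1]{seidellectures}}]\label{thm:seidel}
\leavevmode
\begin{enumerate}
\item The map $\psi$ is isotopic to the identity through diffeomorphisms compactly supported in $U$.
\item There is a smooth family of symplectic forms $\omega^s$ on $M$ and symplectomorphisms $\psi^s$ of $(M,\omega^s)$, starting at $(\omega_M,\psi)$, such that $\psi^s$ is symplectically isotopic to the identity for $s>0$.
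\end{enumerate}
\end{thm}

\subsection{The total spaces}\label{subsec:total}

Fix $N \geq 3$ and put $d := 2N-4$. Equip $T := \R^d/\Z^d$ with the form $\sigma := \sum_i db_{2i-1}\wedge db_{2i}$. For a profile $h$, define
\[
Y(h) := (M \times \R^d)/\Z^d, \qquad \gamma\cdot(w,b) := (\psi_h^{-\gamma_1}(w),\, b+\gamma).
\]
The formula $\wt{\iota}(w,b) := (\iota(w),\, b + \tfrac12 e_2)$ defines a free involution of $Y(h)$, and we set
\[
X(h) := Y(h)/\wt{\iota}.
\]
This is an $M$-bundle over the torus $T' := T/\langle \tfrac12 e_2\rangle$. The following structures descend to both $Y(h)$ and $X(h)$:
\begin{itemize}
\item the closed form $\Omega$ pulled back from $\omega_M$, and the symplectic form $\Omega + \sigma$;
\item the \emph{horizontal distribution} $\calH := \ker\Omega$, whose leaves are the images of the sets $\{w\}\times\R^d$;
\item the map $a(w,b) := (a_M(w),b)$, with values in $A \times T$ and $A \times T'$ respectively.
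\end{itemize}

We write $Y_k := Y(kG)$ and $X_k := X(kG)$, and denote the symplectic form on either by $\omega_k$. In particular, $Y_0 = M \times T$, and $X_0$ is a smooth projective variety with K\"ahler form $\omega_0$. For $N>3$, the manifold $X_k$ is the product of its six-dimensional version with a torus.

Let $Y_U \subset Y(h)$ and $X_U \subset X(h)$ be the subbundles with fiber $U$. The complement of $X_U$ does not depend on $h$. The closure of $X_U$ is a disk bundle over the \emph{core}
\[
C := (S \times T)/\wt{\iota},
\]
which is also independent of $h$.

\begin{lemma}\label{lem:cohomology}
For every profile $h$:
\begin{enumerate}
\item the map $a^*: H^*(A \times T';\R) \to H^*(X(h);\R)$ is an isomorphism;
\item we have $H^2(\ovl{X}_U,\bdy \ovl{X}_U) = 0$, with integer or real coefficients;
\item we have $[\Omega] = a^*[\omega_A] = -c_1(X(h))$ in real cohomology.
\end{enumerate}
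\end{lemma}

\begin{proof}
The map $\psi_h$ is isotopic to a power of $\psi$, so it acts trivially on $H^*(M;\R)$. The local system $H^*(M;\R)$ on $T'$ therefore splits into the constant system $H^*(A;\R)$ and a summand on which one generator of $\pi_1(T')$ acts by $-1$. The second summand has no cohomology. Comparing Leray--Serre spectral sequences gives (1).

By duality, the group in (2) is $H_{2N-2}(C)$. This vanishes because $C$ is a closed connected nonorientable manifold of dimension $2N-2$.

For $h=0$, statement (3) follows by pulling back to $M \times T$. In general, (2) shows that restriction to the complement of $X_U$ is injective on $H^2$. On that complement, all three classes agree with those for $h=0$.
\end{proof}

By (1), every symplectic form on $X_k$ is toral, and so is its pullback to any covering space. On $Y_k$, the map $a$ identifies $H_1(Y_k;\Z)/\text{torsion}$ with $H_1(A;\Z)\oplus\Z^d$. It is injective on $H^2(\,\cdot\,;\R)$, by (1) and the injectivity of pullback under finite coverings. Hence \S\ref{sec:floer} applies to $Y_k$, and by (3) we have
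\begin{equation}\label{eq:classes}
[\omega_k] = a^*[\omega_A + \sigma], \qquad c_1(Y_k) = -a^*[\omega_A].
\end{equation}

\subsection{Smooth and formal triviality}

We do not claim that the isotopy in Theorem \ref{thm:seidel}(1) can be made $\iota$-equivariant. It is enough that, after squaring, it becomes equivariant up to homotopy.

\begin{prop}\label{prop:formal}
If $k$ is divisible by $4$, there is a diffeomorphism $\Phi_k: X_0 \to X_k$ such that:
\begin{enumerate}
\item it covers the identity of $T'$ and is the identity outside $X_U$, so that $a \circ \Phi_k = a$;
\item the forms $\Phi_k^*\omega_k$ and $\omega_0$ are cohomologous, and homotopic through nondegenerate two-forms;
\item for $N=3$, the map $\Phi_k|_C$ and the inclusion $C \subset X_k$ agree on $H_2(C;\Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
By taking products with a torus, we may assume $N=3$.

Let $\calD$ be the identity component of the group of compactly supported diffeomorphisms of $U$, and let $\wt{\calD}$ be its universal cover, a central extension of $\calD$. Conjugation by $\iota$ lifts to an involutive automorphism $x \mapsto x^\iota$ of $\wt{\calD}$. By Theorem \ref{thm:seidel}(1), we can choose a lift $x$ of $\psi^{-1}$. Then $x^\iota$ is another lift of $\psi^{-1}$, so it differs from $x$ by a central element and commutes with $x$. Consequently $xx^\iota$ is an $\iota$-invariant lift of $\psi^{-2}$.

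This means that there is a path $f$ in $\calD$ from the identity to $\psi^{-2}$ which is homotopic rel endpoints to $\iota f\iota^{-1}$. View the homotopy as a map on $[0,1]\times[0,\tfrac12]$, chosen stationary in the normal direction near each edge. It extends to a smooth map $F:\R^2 \to \calD$ with
\[
F(b+e_1) = \psi^{-2}F(b), \qquad F(b+\tfrac12 e_2) = \iota F(b)\iota^{-1}.
\]
For even $k$, the formula
\[
\Phi_k(w,b) := \big(F(\tfrac{k}{2}b_1,\,b_2)(w),\; b\big)
\]
then defines a diffeomorphism $X_0 \to X_k$ satisfying (1).

The forms $\Phi_k^*\omega_k$ and $\omega_0$ agree outside $X_U$, so they are cohomologous by Lemma \ref{lem:cohomology}(2). In dimension six, nondegenerate two-forms inducing a given orientation are sections of a bundle with fiber homotopy equivalent to $SO(6)/U(3) = \mathbb{CP}^3$. The only nonzero homotopy group of this fiber in degrees at most six is $\pi_2 = \Z$. Thus the only obstruction to a homotopy rel the complement of $X_U$ lies in $H^2(\ovl{X}_U,\bdy\ovl{X}_U;\Z) = 0$. This proves (2).

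Finally, $H_2(C;\Z)$ is generated by the fiber $S$ and the constant section through a point $w_0 \in S$ fixed by $\iota$. Clearly $\Phi_k$ preserves the class of $S$. Since $U$ is simply connected, the constant section of $X_U \to T'$ and its image under $\Phi_k$ are homotopic if their difference class in
\[
H^2(T';\pi_2(U)) \cong \Z/2
\]
vanishes. Here the coefficients are twisted by $\iota$, which acts on $\pi_2(U) = \Z$ by $-1$. Both sections are pulled back from the case $k=2$ under the covering $b_1 \mapsto \frac{k}{2}b_1$. The difference class is therefore a multiple of $k/2$, and (3) follows.
\end{proof}

\section{Closed holomorphic curves}\label{sec:curves}

\subsection{Almost complex structures adapted to the foliation}\label{subsec:adapted}

Identify $T^*S^2\setminus S$ with the punctured affine quadric cone, and let $J_{\mathrm{cone}}$ be the resulting complex structure. It is compatible with the symplectic form and of contact type. It is also invariant under $O(3)$ and under the geodesic flow.

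Choose an $\iota$-invariant compatible almost complex structure $J_M$ on $M$ which equals $J_{\mathrm{cone}}$ on $U$ outside a small neighborhood of $S$. Let $j$ be a constant complex structure on $\R^d$ tamed by $\sigma$. At a point $(w,b)$ of $M \times \R^d$, consider
\begin{equation}\label{eq:split}
(\phi_h^{-b_1})_*J_M \oplus j \quad \text{for } w \in U, \qquad J_M \oplus j \quad \text{for } w \notin U.
\end{equation}
The two formulas agree near $\bdy U$, where $\phi_h^{-b_1}$ is a fixed time map of the geodesic flow. The result descends to a tame almost complex structure on $X(h)$, which we call the \emph{split structure}.

More generally, suppose that $J$ equals $j$ on $\calH$ and is $C^0$-close to the split structure. Then $J$ is tame, and the structure it induces on the quotient by $\calH$ is tamed by $\Omega$. Hence
\begin{equation}\label{eq:semipositive}
\Omega(v,Jv) \geq 0, \quad \text{with equality only for } v \in \calH.
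\end{equation}

\begin{lemma}\label{lem:horizontal}
For a generic such $J$, every closed $J$-holomorphic curve in $X(h)$ is tangent to $\calH$.
\end{lemma}

\begin{proof}
Every curve factors through a simple one. So let $u$ be a simple curve, of genus $g$ and class $\beta$, which is not everywhere tangent to $\calH$. It has an injective point at which some tangent vector $v$ lies outside $\calH$.

The allowed variations of $J$ are the $J$-antilinear endomorphisms vanishing on $\calH$. These take arbitrary values on $v$, because the complex line spanned by $v$ meets $\calH$ trivially. The standard transversality argument \cite[\S 3.2]{mcduffsalamon}, with the complex structure on the domain allowed to vary, therefore applies. For generic $J$, such curves form a manifold of dimension
\[
(N-3)(2-2g) + 2c_1(\beta).
\]
We have $g \geq 1$, since the symplectic form is toral. We also have $c_1(\beta) = -\Omega(\beta) < 0$, by Lemma \ref{lem:cohomology}(3) and \eqref{eq:semipositive}. The dimension is negative, so there are no such curves.
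\end{proof}

\begin{prop}\label{prop:nocurves}
If $N \geq 4$, the form $\omega_k$ on $X_k$ tames an almost complex structure with no closed holomorphic curves.
\end{prop}

\begin{proof}
A closed holomorphic curve in $(T',j)$ represents a nonzero $j$-invariant class in $H_2(T';\Z) \subset \Lambda^2\R^d$. Since $d \geq 4$, no nonzero bivector is invariant under a nonempty open set of complex structures. Thus each integral class imposes a nowhere dense condition on $j$. As taming is an open condition, we can choose $j$ tamed by $\sigma$ so that $(T',j)$ has no closed holomorphic curves.

Now take $J$ as in Lemma \ref{lem:horizontal}. A closed $J$-holomorphic curve would be tangent to $\calH$, and would therefore project to a closed holomorphic curve in $(T',j)$.
\end{proof}

\subsection{The six-dimensional case}

For $N=3$, the compact leaves of $\calH$ are holomorphic tori, and twisting creates many new ones. We show that the new ones contribute nothing.

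We recall the form of the invariants in \cite{ruantian}. For $2g+q \geq 3$, one passes to a finite cover of $\ovl{\calM}_{g,q}$ carrying a universal curve, and solves $\ovl{\bdy}_J u = \nu$ for maps in class $\beta$. The inhomogeneous term $\nu$ depends on a point of the universal curve and a point of the target $X$. In the absence of holomorphic spheres, the solution space is compact. For generic $\nu$ it defines a pseudocycle. Dividing by the degree of the cover gives a class
\[
GW_{g,q,\beta} \in H_*(\ovl{\calM}_{g,q}\times X^q;\Q),
\]
which is invariant under symplectic deformation. For $\beta = 0$, this class depends only on the homotopy class of the almost complex structure.

\begin{prop}\label{prop:gw}
If $N=3$ and $k$ is divisible by $4$, then $\Phi_k$ identifies the Gromov--Witten invariants of $X_0$ and $X_k$.
\end{prop}

\begin{proof}
The case $\beta=0$ follows from Proposition \ref{prop:formal}(2). If $\Omega(\beta) \neq 0$, both invariants vanish by Lemma \ref{lem:horizontal}. So assume that $\beta \neq 0$ and $\Omega(\beta) = 0$.

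We first change profiles. Choose $0<r_1<r_2<\rho$ such that $J_M = J_{\mathrm{cone}}$ on a neighborhood of $\{r \geq r_1\}$ in $U$. Let $h_0$ be a profile with final slope $0$ such that, near $[r_1,r_2]$, the function $h_0'/2\pi$ is an irrational constant. Let $\chi$ be a function equal to $0$ near $[0,r_1]$ and to $1$ near $[r_2,\rho]$. Define $h_k$ by
\[
h_k' = h_0' + 2\pi k\chi.
\]
Linear interpolation of profiles deforms $X_0$ to $X(h_0)$ and $X_k$ to $X(h_k)$. These deformations are trivial outside $X_U$ and near $C$, and they preserve $a$.

Call $\{r_1 \leq r \leq r_2\}$ the \emph{shell}. Off the shell we have $\psi_{h_k} = \psi_{h_0}$, so the complements of the shells in $X(h_0)$ and $X(h_k)$ are identified. The split structures \eqref{eq:split} agree under this identification, because $J_{\mathrm{cone}}$ is invariant under the geodesic flow. The complement of the shell has two components, one retracting onto $C$ and the other onto the complement of $X_U$. By Proposition \ref{prop:formal}(1) and (3), the identification is compatible with $\Phi_k$ on integral second homology.

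We compute with the split structures. By \eqref{eq:semipositive}, a stable map of class $\beta$ has image in a single compact leaf of $\calH$. The function $r$ is constant on leaves. Where $h'/2\pi$ is irrational, $\psi_h$ has no periodic points and there are no compact leaves. By Gromov compactness, for sufficiently small $\nu$ we conclude that:
\begin{itemize}
\item in $X(h_0)$, every solution avoids the shell;
\item in $X(h_k)$, every solution either avoids the shell or lies in its interior.
\end{itemize}
Choose $\nu$ to vanish near the boundary of the shell, and to be the same for both manifolds off the shell. The solutions avoiding the shell are then the same for both. They give the same class in $\ovl{\calM}_{g,q}\times(A\times T')^q$ after applying $a$ to the evaluation maps. This determines their contribution to the invariant, by Lemma \ref{lem:cohomology}(1).

It remains to show that the solutions in the shell of $X(h_k)$ contribute zero. The geodesic flow defines a free circle action on the shell, which preserves both the split structure and the map $a$. We choose $\nu$ to be invariant there. Transversality can still be achieved: since the action is free, an invariant variation of $\nu$ can be supported near any one point of the domain and can take any value at its image.

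The circle now acts freely on this part of the solution space, and the map to $\ovl{\calM}_{g,q}\times(A\times T')^q$ is constant on orbits. This map therefore factors through a space of smaller dimension, so the pseudocycle is rationally null-homologous. By Lemma \ref{lem:cohomology}(1) again, the contribution to $GW_{g,q,\beta}$ vanishes.
\end{proof}

\section{Squared Dehn twists and the growth of Floer homology}\label{sec:growth}

We now compute $HF(Y_k,\omega_k;\gamma)$, up to a bounded error, for $\gamma \in \Z^d \subset H_1(A;\Z)\oplus\Z^d$. By \eqref{eq:classes} we have $\theta_{\omega_k} = \sigma(\cdot,\gamma)$. For $H=0$, the vector field $V$ is thus the horizontal lift of the constant vector field $\gamma$. Its time-one map acts on each fiber by $\psi^{K}$, where
\[
K := k\gamma_1.
\]

\subsection{The local model}\label{subsec:local}

Consider the map
\[
\Theta(w,b) := \big(\phi_G^{kb_1}(w),\; b + kG(w)e_2\big),
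\]
which descends to a diffeomorphism $Y_U \to U \times T$. Under $\Theta$, the form $\omega_M$ pulls back to $\omega_M - k\,db_1\wedge dG$, and $\sigma$ pulls back to $\sigma + k\,db_1\wedge dG$. So $\Theta$ is a symplectomorphism onto the product. It sends $V$ to $X_{KG} + \gamma$.

Let $h$ be any profile with final slope $2\pi K$. After adding a constant, $h - KG$ is compactly supported in $U$, and we use it as the Hamiltonian $H$ on $Y_k$. On $U \times T$, our vector field becomes $X_h + \gamma$. We remove the term $\gamma$ by the substitution $b \mapsto b - t\gamma$.

After these changes, loops of class $\gamma$ in $Y_U$ become contractible loops in $U\times T$. Equation \eqref{eq:floer} becomes Floer's equation for the Hamiltonian $h(r)$. Up to an additive constant, $\calA$ becomes the usual action functional. The one-periodic orbits occur where $h'(r) \in 2\pi\Z$, and they have action $rh'(r) - h(r)$.

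We will compare with the following known computation.

\begin{thm}\label{thm:viterbo}
Let $K \geq 1$. Let $h_\infty(r)$ be a convex Hamiltonian on $T^*S^2$ which is constant near the zero section and has slope $(2K-1)\pi$ at infinity. Then $\rk HF(T^*S^2;h_\infty) = 4K-2$.
\end{thm}

\noindent Indeed, by the filtered form of Viterbo's theorem \cite{salamonweber,weber}, this group is the mod $2$ homology of the sublevel set of the energy functional containing the closed geodesics of length less than $(2K-1)\pi$. The critical manifolds in that set are $S^2$ and $K-1$ copies of $\mathbb{RP}^3$. The energy functional of the round sphere is perfect over $\F_2$ by \cite{ziller}.

\subsection{The rank computation}

\begin{prop}\label{prop:growth}
There is a constant $C_0$ such that, for all $\gamma \in \Z^d$,
\[
\Big|\, \rk HF(Y_k,\omega_k;\gamma) - 2^{d+2}\,|k\gamma_1| \,\Big| \leq C_0.
\]
\end{prop}

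\begin{proof}
If $K=0$, then $V$ generates a circle action. Composing with the inverse action reduces us to the Floer homology of a small autonomous Hamiltonian, whose rank is at most the number of critical points of a fixed Morse function on $Y_k$. Reversing time identifies the complex for $-\gamma$ with the dual of the complex for $\gamma$. We may therefore assume $K \geq 1$.

\medskip
\noindent\emph{Step 1: the Hamiltonian.} For a small $\e \in (0,\rho/4)$, choose a convex profile $h$ with $h(0)=0$ such that:
\begin{itemize}
\item $h' = (2K-1)\pi$ on $[\e,\rho/2]$;
\item $(2K-1)\pi < h' < 2\pi K$ on $(\rho/2,3\rho/4)$;
\item $h' = 2\pi K$ on $[3\rho/4,\rho]$.
\end{itemize}
The orbits fall into two groups. The \emph{inner} orbits lie in $\{r<\e\}$ and have action in $[0,2\pi K\e]$. The \emph{outer} orbits fill the connected set
\[
B := Y_k \setminus \{r < 3\rho/4\} \cong (M\setminus U)\times T.
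\]
Since $(rh'-h)' = rh''$, their common action is at least $\pi\rho/2$. We take $\e$ so small that $2\pi K\e < \pi\rho/2$. After a small nondegenerate perturbation, the inner orbits then span a subcomplex $CF_{\mathrm{in}}$. Let $CF_{\mathrm{out}}$ be the quotient complex.

We choose the perturbation and the almost complex structure to be split on $\{r \leq \rho/2\}\times T$, in the coordinates of \S\ref{subsec:local}. On the first factor, the perturbation is supported in $\{r<\e\}$, and the almost complex structure is $J_{\mathrm{cone}}$ on $\{\e \leq r \leq \rho/2\}$. On the second factor, we use a small Morse function and a constant complex structure. Elsewhere the choices are generic.

\medskip
\noindent\emph{Step 2: the outer orbits.} On $\{r > \rho/2\}$, let $g$ be the function $h - 2\pi Kr$, normalized to vanish near $r=\rho$ and extended by zero outside $Y_U$. It vanishes on $B$. Off $B$ it is positive and has no critical points. Near $B$, our flow is the composition of a symplectic circle action with the flow of $g$, and $g$ is $C^2$-small on a sufficiently small neighborhood of $B$.

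After undoing the circle action, we perturb $g$ by a small multiple of a fixed Morse function on $B$ which increases outward near $\bdy B$. The orbits near $B$ are then the critical points of that Morse function. Their number is independent of $\gamma$, so the dimension of $CF_{\mathrm{out}}$ is bounded independently of $\gamma$.

\medskip
\noindent\emph{Step 3: confinement.} We claim that, for small $\e$, every Floer cylinder $u$ between inner orbits stays in $\{r<\rho/2\}$.

Suppose not. Let $v$ be the $U$-component of $u$ on the part of the domain which maps to
\[
W := \{\rho/4 < r < \rho/2\}.
\]
There $v$ solves Floer's equation for the Hamiltonian $(2K-1)\pi r$. Pull back to the double cover $\R\times\R/2\Z$ of the cylinder and put
\[
\wt{v}(s,t) := \phi_r^{-(2K-1)\pi t}\big(v(s,t)\big).
\]
This is well defined, since the geodesic flow has period $2\pi$. It is $J_{\mathrm{cone}}$-holomorphic, since that flow preserves $J_{\mathrm{cone}}$. It is proper as a map to $W$, because both ends of $u$ lie in $\{r<\e\}$. Finally, it meets the level $r = 3\rho/8$, because the domain of $u$ is connected.

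By the monotonicity lemma, $\wt{v}$ has area at least a constant $c>0$ depending only on $\rho$. This area is at most $2E(u)$. On the other hand, $E(u)$ is at most $2\pi K\e$, up to the arbitrarily small effect of the perturbation. Taking $2\pi K\e < c/2$ gives a contradiction.

\medskip
\noindent\emph{Step 4: the inner orbits.} Extend $h|_{[0,\rho/2]}$ linearly to a Hamiltonian $h_\infty$ on $T^*S^2$. By the maximum principle, the Floer cylinders of $h_\infty$ in $T^*S^2\times T$ also stay in $\{r<\rho/2\}$. Together with Step 3, this identifies $CF_{\mathrm{in}}$ with the Floer complex of our split data on $T^*S^2\times T$. By the K\"unneth formula and Theorem \ref{thm:viterbo}, its homology has rank $2^d(4K-2)$.

The long exact sequence of the subcomplex $CF_{\mathrm{in}}$, combined with Step 2, finishes the proof.
\end{proof}

\subsection{Completing the proofs of Theorem \ref{thm:toral} and Theorem \ref{thm:main}}

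\begin{proof}[Proof of Theorem \ref{thm:toral}]
The construction of $Y_k$ makes sense for any symplectic form on $M$ and any symplectomorphism of it. A smooth path of such pairs gives a deformation equivalence. By Theorem \ref{thm:seidel}(2), the pair $(\omega_M,\psi^k)$ is connected to $(\omega^s,\mathrm{id})$ for small $s>0$, and hence to $(\omega_M,\mathrm{id})$. So each $Y_k$ is deformation equivalent to $Y_0$.

For the second assertion, view the toral class $c_1(Y_k)$ as an alternating form on $H_1(Y_k;\Z)/\text{torsion}$. By \eqref{eq:classes}, its kernel is exactly $\Z^d$. For $\gamma$ in this kernel, Proposition \ref{prop:growth} gives
\[
\kappa_k(\gamma) := \lim_{m\to\infty}\frac{1}{m}\rk HF(Y_k,\omega_k;m\gamma) = 2^{d+2}\,|k\gamma_1|.
\]
A deformation equivalence from $Y_k$ to $Y_l$ preserves $c_1$, so it identifies the two kernels. If the path consists of toral forms, then it also identifies $\kappa_k$ with $\kappa_l$, by Proposition \ref{prop:invariance}. The image of $\kappa_k$ is $2^{d+2}k\,\Z_{\geq 0}$, which determines $k$.
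\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that each deformation class contains $X_l$ for only finitely many $l \geq 0$.

Suppose that $X_l$ is deformation equivalent to $X_k$. By Lemma \ref{lem:cohomology}(1), every form along the deformation is toral. Lifting the equivalence, we see that $Y_l$ is deformation equivalent through toral forms to some double cover of $X_k$. There are only finitely many such covers. By Theorem \ref{thm:toral}, each of them arises for at most one value of $l$. This proves the claim.

We can therefore choose multiples $0 = k_0 < k_1 < k_2 < \dots$ of $4$ for which the manifolds $X_{k_i}$ are pairwise deformation inequivalent. Put
\[
X := X_0, \qquad \omega^{(0)} := \omega_0, \qquad \omega^{(i)} := \Phi_{k_i}^*\,\omega_{k_i} \quad (i \geq 1).
\]
Then (4) holds by construction, and (1) is Proposition \ref{prop:formal}(2). Statement (3) is Proposition \ref{prop:nocurves}. For $N \geq 4$, statement (2) follows from (1) and (3), while for $N=3$ it is Proposition \ref{prop:gw}.

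Finally, each $\Phi_{k_i}$ covers the identity of $T'$, so it lifts to a diffeomorphism $Y_0 \to Y_{k_i}$. Hence (5) holds for the double cover $Y_0 = M\times T$, by the first assertion of Theorem \ref{thm:toral}.
\end{proof}

\end{document}
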